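\documentclass[a4paper,10pt]{amsart}
\usepackage[top=0.8in, bottom=0.8in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\iI}{\mathcal{I}}
\newcommand{\jJ}{\mathcal{J}}
\newcommand{\qQ}{\mathcal{Q}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
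\newcommand{\dR}{\mathbf{R}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\vd}{\mathrm{vd}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\title[Sheaf counting and GV invariants in all dimensions]
{Sheaf counting and genus zero Gopakumar-Vafa \\ invariants in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of any dimension. We construct an integral, deformation invariant virtual class on the moduli space of one dimensional stable sheaves on $X$ with Euler characteristic one. It is supported on push-forwards of structure sheaves of possibly non-reduced curves of genus zero. When $-K_X$ is nef, we prove that it determines the genus zero Gromov-Witten class through the multiple cover formula, modulo rational equivalence on the Chow variety. In particular, genus zero Gopakumar-Vafa type invariants of Calabi-Yau manifolds of every dimension are virtual counts of stable sheaves. The class satisfies a Lefschetz principle, which gives a formula of Cao-Toda type for tautological invariants of 4-folds that need not be Calabi-Yau.
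\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $X$ be a complex smooth projective variety of dimension $m\geqslant 3$ with $K_X\cong\oO_X$. Removing the contributions of multiple covers from its genus zero Gromov-Witten (GW) invariants gives the Gopakumar-Vafa (GV) type invariants
\begin{align}\label{intro GV}
n_{0,\beta}(\gamma_1,\ldots,\gamma_l),\qquad \beta\in H_2(X,\ZZ),\quad \gamma_i\in H^*(X,\ZZ),
\end{align}
see \cite{AM, KP, PZ} and Section \ref{sect GV}. Ionel-Parker \cite[Theorem 9.2]{IP} showed by symplectic methods that they are integers. One would like to know which algebraic objects these integers count.

In low dimensions the proposed answer involves the moduli space $M_1(X,\beta)$ of one dimensional stable sheaves $F$ with $[F]=\beta$ and $\chi(F)=1$. For $m=3$, Katz \cite{Katz} proposed to use its Donaldson-Thomas virtual class. For $m=4$, Cao-Maulik-Toda \cite{CMT1} proposed to use its $\mathrm{DT}_4$ virtual class \cite{BJ, OT}. They also formulated a version for stable pairs \cite{CMT2}, recently proved by Karpov-Thimm \cite{KT}. Cao-Toda \cite{CT} conjectured that tautological integrals over moduli of stable pairs on a fibered Calabi-Yau 4-fold recover the GV invariants of its vertical divisors. A key step of \cite{CT} takes place on a 4-fold which is not Calabi-Yau, where the moduli spaces happen to be smooth.

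All of these virtual classes come from Serre duality on $\Ext^*(F,F)$. On a general 4-fold, and in every dimension $m\geqslant 5$, duality does not control the higher Ext groups and these constructions do not apply, although the invariants \eqref{intro GV} continue to exist. The purpose of this paper is to remove the restriction on the dimension, in genus zero.

\subsection{Our construction}
From now on $X$ is any complex smooth projective variety, of dimension $m$, and $\beta\neq 0$ is an effective curve class. Put
$$\vd:=m-3+c_1(X)\cdot\beta.$$
A \textit{genus zero curve} is a proper one dimensional scheme $\Gamma$ with $H^0(\oO_\Gamma)=\CC$ and $H^1(\oO_\Gamma)=0$. It may be non-reduced. Let $\fM$ be the closure of the smooth curves in the stack of all genus zero curves. A \textit{rational membrane} in $X$ is a finite morphism
$$f\colon \Gamma\to X,\qquad \Gamma\in\fM,$$
such that $f_*\oO_\Gamma$ is a stable sheaf. We write $R(X,\beta)$ for the moduli stack of rational membranes of class $\beta$.

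\begin{thm}\label{intro thm 1}\emph{(Theorems \ref{thm closed}, \ref{thm vir})}
The stack $R(X,\beta)$ is a projective scheme, and $f\mapsto f_*\oO_\Gamma$ is a closed immersion
$$R(X,\beta)\hookrightarrow M_1(X,\beta).$$
It has a canonical perfect obstruction theory relative to $\fM$, and hence a deformation invariant virtual class with integer coefficients. We denote its push-forward by
$$[M_1(X,\beta)]^{\vir}_0\in A_{\vd}(M_1(X,\beta),\ZZ).$$
\end{thm}

Thus a stable limit of structure sheaves of rational curves is a sheaf of algebras in a unique way. The virtual class comes from deforming the algebra, and the groups $\Ext^{i}(F,F)$ play no role.

\subsection{The Gopakumar-Vafa formula}
Let $\Ch(X,\beta)$ be the image of $\Mbar_{0,0}(X,\beta)$ in the Chow variety of $X$. Let
$$\Ch^+(X,\beta)\subseteq \Ch(X,\beta)$$
be the open subset of cycles in which every component $C$ of multiplicity at least two satisfies $c_1(X)\cdot C\geqslant 0$. It is the whole space if $-K_X$ is nef. We write $\cyc$ for the cycle map of $\Mbar_{0,0}(X,\beta)$. For $k\alpha=\beta$, we write $\cyc_k\colon R(X,\alpha)\to\Ch(X,\beta)$ for $k$ times the cycle map. The following is our main result.

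\begin{thm}\label{intro thm 2}\emph{(Section \ref{sect proof})}
For any smooth projective variety $X$, the following holds in $A_{\vd}(\Ch^+(X,\beta),\QQ)$:
\begin{align*}
\cyc_*[\Mbar_{0,0}(X,\beta)]^{\vir}=
\begin{cases}
\displaystyle\sum_{k\alpha=\beta}\frac{1}{k^3}\,\cyc_{k*}[R(X,\alpha)]^{\vir} & \text{if } c_1(X)\cdot\beta=0,\\[3ex]
\cyc_{1*}[R(X,\beta)]^{\vir} & \text{otherwise}.
\end{cases}
\end{align*}
\end{thm}

For a universal sheaf $\mathbb{F}$ on $M_1(X,\beta)\times X$, define primary insertions by
$$\tau(\gamma):=\pi_{M*}(\ch_{m-1}(\mathbb{F})\cup\pi_X^*\gamma).$$

\begin{cor}\label{intro cor}\emph{(Corollary \ref{cor GV})}
Let $X$ be a Calabi-Yau manifold of any dimension $m\geqslant 3$. For all $\beta$ and all $\gamma_1,\ldots,\gamma_l$, we have
$$n_{0,\beta}(\gamma_1,\ldots,\gamma_l)=\int_{[M_1(X,\beta)]^{\vir}_0}\tau(\gamma_1)\cdots\tau(\gamma_l).$$
\end{cor}

To our knowledge this is the first sheaf theoretic interpretation of \eqref{intro GV} for general Calabi-Yau manifolds of dimension at least five. For Fano manifolds, the same integrals give the genus zero GW invariants.

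\subsection{Tautological invariants}
A membrane gives a Joyce-Song stable pair $\oO_X\to f_*\oO_\Gamma$ with Euler characteristic one, in the sense of \cite{CT}. A vector bundle $V$ on $X$ therefore has a tautological complex $V^{[1]}$ on $R(X,\beta)$, with fibers $\dR\Gamma(f^*V)$. Our classes satisfy a Lefschetz principle for these complexes (Proposition \ref{prop Lef}), analogous to the one of Park \cite{Park} on Calabi-Yau 4-folds. It has the following consequence.

\begin{cor}\emph{(Corollary \ref{cor taut})}
Let $i\colon D\hookrightarrow X$ be a smooth divisor in a smooth projective 4-fold and $L=\oO_X(D)$. Suppose that $L\cdot C=c_1(X)\cdot C\geqslant 0$ for every component $C$ of a cycle in $\Ch(X,\beta)$. Then
$$\int_{[R(X,\beta)]^{\vir}}e(L^{[1]})=\sum_{i_*\alpha=\beta}n_{0,\alpha}(D).$$
\end{cor}

Here $n_{0,\alpha}(D)$ is defined by GW theory. The formula has the shape of the $n=1$ Joyce-Song case of the conjecture of \cite{CT}. The hypothesis holds in the fibered Calabi-Yau setting considered there, and also for anticanonical divisors in Fano 4-folds.

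Our results concern genus zero only. We do not compare $[M_1(X,\beta)]_0^{\vir}$ with the Donaldson-Thomas classes in dimensions three and four, so the conjectures of \cite{Katz, CMT1, CT} about those classes are not addressed here. In dimension four the two classes differ in general, since the $\mathrm{DT}_4$ class also receives contributions from elliptic curves \cite{CMT1}.

\subsection{Method and related works}
Moduli of finite maps from non-reduced curves were introduced by H{\o}nsen \cite{Hon}. They were proposed as moduli of membranes by Nekrasov-Okounkov \cite[Section 4]{NO}, from whom we borrow the word. Their stability conditions differ from ours. For $X=\PP^N$ with $N\geqslant 3$, the space $R(X,\beta)$ is the Simpson compactification of the smooth rational curves. In low degrees, Chung-Kiem \cite{CK} and Chung-Hong-Kiem \cite{CHK} related it to the space of stable maps by explicit blow-ups. The count of twisted cubics on the quintic by Ellingsrud-Str{\o}mme \cite{ES} is the classical example of a compactification on which multiple covers do not contribute. A different integral refinement of GW invariants, using symplectic perturbations, is due to Bai-Xu \cite{BX}.

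The proof of Theorem \ref{intro thm 2} follows the strategy of Ionel-Parker \cite{IP} and Pardon \cite{Par}: after a perturbation, a dimension count leaves only multiples of smooth curves. The idea of letting the perturbation depend on the cycle is Pardon's. Our perturbations are algebraic. We construct one family of curves with $H^1(\oO)=0$ through which all stable maps and all membranes in an ambient projective space factor, and we perturb the equations of $X$ on this family.

\section{Definitions and virtual classes}

\subsection{Genus 0 GV type invariants}\label{sect GV}
Let $\mathrm{GW}_{0,\beta}(\gamma_1,\ldots,\gamma_l)$ be the integral of $\prod_i\mathrm{ev}_i^*\gamma_i$ over $[\Mbar_{0,l}(X,\beta)]^{\vir}$. For classes with $c_1(X)\cdot\beta=0$, the GV type invariants are defined recursively by
\begin{align}\label{def GV}
\mathrm{GW}_{0,\beta}(\gamma_1,\ldots,\gamma_l)=\sum_{k\alpha=\beta}k^{l-3}\,n_{0,\alpha}(\gamma_1,\ldots,\gamma_l).
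\end{align}
The only GW computation we use is the Aspinwall-Morrison formula \cite{AM, Manin}. If $\pi$ is the universal curve over $\Mbar_{0,0}(\PP^1,k)$ and $\varphi$ is the universal map, then
\begin{align}\label{AM}
\int_{\Mbar_{0,0}(\PP^1,k)}c_{2k-2}\left(R^1\pi_*\varphi^*\oO_{\PP^1}(-1)^{\oplus 2}\right)=\frac{1}{k^3}.
\end{align}

\subsection{Unipotently generated sheaves}
The sheaves whose cohomology we take will have support which is proper over an affine noetherian scheme, with fibers of dimension at most one. For such sheaves $H^2$ vanishes, so $H^1$ is right exact. We use the following consequence without further comment: if $H^1(G)=0$, then $H^1$ vanishes on every quotient of $G$, and on $G\otimes V$ for every globally generated $V$. We call $G$ \textit{acyclic} if $H^0(G)=H^1(G)=0$.

\begin{defi}
A coherent sheaf on a noetherian scheme is \emph{unipotently generated} if it has a finite filtration by coherent subsheaves whose successive quotients are globally generated.
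\end{defi}

\begin{lem}\label{lem ug}
\emph{(i)} Quotients, extensions and tensor products of unipotently generated sheaves are unipotently generated.

\emph{(ii)} If $G$ is unipotently generated and $H^0(G')=0$, then $\Hom(G,G')=0$.

\emph{(iii)} Every coherent sheaf $G$ has a largest unipotently generated subsheaf $G^u$, and $H^0(G/G^u)=0$. If $G$ is a sheaf of algebras, then $G^u$ is a subalgebra.
\end{lem}
\begin{proof}
For (i), use the induced filtrations. Part (ii) follows by induction on the length of the filtration. By (i), a sum of unipotently generated subsheaves is unipotently generated, so $G^u$ exists. A nonzero section of $G/G^u$ would enlarge it. If $G$ is an algebra, then the images of $\oO$ and of $G^u\otimes G^u$ lie in $G^u$ by (i).
\end{proof}

A one dimensional sheaf $F$ on $X$ with $\chi(F)=1$ is stable if and only if every nonzero quotient of $F$ has positive Euler characteristic. This condition does not depend on a polarization, and $M_1(X,\beta)$ is a fine projective moduli scheme.

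\begin{lem}\label{lem stable}
Let $F$ be a one dimensional sheaf on $X$ with $H^0(F)=\CC$ and $H^1(F)=0$. Then $F$ is stable if and only if it is unipotently generated.
\end{lem}
\begin{proof}
All quotients of $F$ have $H^1=0$. So $F$ is stable if and only if every nonzero quotient has a nonzero section. By Lemma \ref{lem ug}, this is equivalent to $F=F^u$.
\end{proof}

\subsection{Rational membranes}
The stack of all proper curves is algebraic and locally of finite type \cite[Proposition 3.3]{dJHS}, and genus zero curves form an open substack. Let $\fM$ be the closure in it of the open substack $B\mathrm{PGL}_2$ of smooth curves, with the reduced structure. It is integral of dimension $-3$.

\begin{defi}
A family of \emph{rational membranes} over a scheme $S$ consists of a family $\pi\colon\Gamma\to S$ in $\fM(S)$ and a morphism $f\colon\Gamma\to X$, such that on every geometric fiber $f_s$ is finite and $f_{s*}\oO_{\Gamma_s}$ is stable. The moduli stack of those with $[f_{s*}\oO_{\Gamma_s}]=\beta$ is denoted by $R(X,\beta)$.
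\end{defi}

We fix an embedding $X\subseteq P:=\PP^N$ with $N\geqslant 3$, and let $d$ be the degree of $\beta$. Since $T_P$ is globally generated, $H^1(f^*T_P)=0$ for every membrane in $P$. So $R(P,d)\to\fM$ is smooth. It follows that $R(P,d)$ is reduced and that membranes with smooth domain are dense in it. Hence it is integral, of dimension
\begin{align}\label{dim P}
(N+1)d+N-3,
\end{align}
and smooth embedded rational curves form a dense open subset.

We will also use the following remark. For a genus zero stable map $f\colon C\to P$, the Leray spectral sequence gives $R^1f_*\oO_C=0$. So $f_*\oO_C$ has $H^0=\CC$ and $H^1=0$, and in particular it is pure. In a family of stable maps these sheaves of algebras form a flat family, compatible with base change.

\begin{thm}\label{thm closed}
The morphism $R(X,\beta)\to M_1(X,\beta)$, $f\mapsto f_*\oO_\Gamma$, is a closed immersion.
\end{thm}
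\begin{proof}
For a flat projective family, factoring through $X$ is a closed condition on the base. So we may assume $X=P$.

Over the open subscheme of $M_1(P,d)$ where $H^1(F)=0$, normalize the universal sheaf so that its direct image is the trivial line bundle. It then has a distinguished section $1$. A family of membranes with underlying sheaf $F$ is a commutative associative product $F\otimes F\to F$ with unit $1$, whose relative spectrum lies in $\fM$. Homomorphisms $F\otimes F\to F$ are represented by a scheme which is affine and of finite type over the base, and the remaining conditions are closed. So $R(P,d)$ is a separated scheme of finite type.

Next we show that $R(P,d)\to M_1(P,d)$ is injective on closed points and on tangent vectors. The difference of two products on $F$, or a first order deformation of a product, is a homomorphism $\mu\colon F\otimes F\to F$ with $\mu(a,1)=0$ for all local sections $a$. It defines a map from $F$ to the sheaf of endomorphisms of $F$ which kill $1$. This sheaf has no nonzero global section, because $F$ is simple. Hence $\mu=0$ by Lemmas \ref{lem stable} and \ref{lem ug}(ii).

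It remains to prove properness. It is enough to check the valuative criterion for a discrete valuation ring $D$ whose generic point gives a smooth embedded rational curve, and we may replace $D$ by an extension. The curve then extends to a stable map $f\colon\cC\to P_D$. Put
$$A:=f_*\oO_{\cC},\qquad F:=A^u.$$
By Lemma \ref{lem ug}, $F$ is a subalgebra of $A$. It is flat over $D$, and it agrees with $A$ on the generic fiber since it contains $1$. We have $H^0(A/F)=0$ by Lemma \ref{lem ug}, and $H^1(A/F)=0$ since $H^1(A)=0$. Therefore
$$\dR\Gamma(F)=\dR\Gamma(A)=D,$$
so $\Spec F$ is a family of genus zero curves. It lies in $\fM$ since its generic fiber is smooth. The geometric special fiber of $F$ is unipotently generated, hence stable by Lemma \ref{lem stable}.
\end{proof}

\subsection{Virtual classes}\label{sect vir}
Let $R=R(X,\beta)$, with universal membrane $\pi\colon\Gamma\to R$, $f\colon\Gamma\to X$. Since $\Gamma$ is pulled back from the flat universal curve over $\fM$, there is a canonical morphism $f^*\Omega_X\to\pi^*\mathbb{L}_{R/\fM}$. By the projection formula, it corresponds to a morphism
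\begin{align}\label{obs}
(\dR\pi_*f^*T_X)^\vee\to\mathbb{L}_{R/\fM}.
\end{align}

We describe \eqref{obs} using the embedding in $P$. Let $I_X$ be the ideal of $X$, and let $E:=N_{X/P}$, which is globally generated. Then $\eE:=\pi_*f^*E$ is a vector bundle on $R$, and
$$\dR\pi_*f^*T_X\cong[\pi_*f^*T_P\to\eE].$$
Let $\iI$ be the ideal of $R$ in $R(P,d)$. Pulling back the equations of $X$ gives a map $f^*(I_X/I_X^2)\to\pi^*(\iI/\iI^2)$, or equivalently
\begin{align}\label{kappa}
\kappa\colon \eE^\vee\to\iI/\iI^2.
\end{align}
After truncation, \eqref{obs} is given by $\kappa$ in degree $-1$ and by the isomorphism $(\pi_*f^*T_P)^\vee\cong\Omega_{R(P,d)/\fM}|_R$ in degree $0$.

\begin{thm}\label{thm vir}
The morphism \eqref{obs} is a relative perfect obstruction theory. The virtual pull-back of $[\fM]$ is the class
\begin{align}\label{vir}
[R(X,\beta)]^{\vir}=0_{\eE}^!\,[C_{R(X,\beta)/R(P,d)}]\in A_{\vd}(R(X,\beta),\ZZ),
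\end{align}
where the normal cone is embedded in $\eE$ by $\kappa$. It is independent of the embedding of $X$ and is deformation invariant.
\end{thm}
\begin{proof}
For the first claim we must show that $\kappa$ is surjective. If not, there is an ideal $\iI'\subset\iI$ of colength one such that $\eE^\vee\to\iI/\iI'$ is zero. The map $f^*I_X\to\pi^*(\iI/\iI')$ then vanishes. So the universal membrane over the subscheme defined by $\iI'$ factors through $X$, which is a contradiction.

Formula \eqref{vir} is now the definition of the virtual pull-back \cite{BF, Man}. The class has dimension $-3+\chi(f^*T_X)=\vd$, and it depends only on \eqref{obs}. For a smooth projective family $\mathcal{X}\to S$ over a smooth curve, the same construction applies with $T_{\mathcal{X}/S}$, relative to $\fM\times S$. Virtual pull-backs commute with Gysin maps \cite{Man}, so the classes of the fibers are the restrictions of a single class on the total space.
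\end{proof}

Replacing $\fM$ by the stack of prestable genus zero curves gives the GW virtual class \cite{Beh}. So \eqref{kappa} and \eqref{vir} also hold for $\Mbar_{0,0}(X,\beta)\subseteq\Mbar_{0,0}(P,d)$.

\section{Sheaves on genus zero curves}

\subsection{A d\'evissage}
The filtration of a sheaf by powers of the nilradical does not preserve the vanishing of $H^1$. On a curve with $H^1(\oO)=0$ there is another filtration which does.

\begin{prop}\label{prop dev}
Let $\Gamma$ be a projective $\CC$-scheme of dimension at most one with $H^1(\oO_\Gamma)=0$, and let $\fn$ be its nilradical. Every coherent sheaf $G$ on $\Gamma$ with $H^1(G)=0$ has a finite filtration whose successive quotients are killed by $\fn$ and have $H^1=0$.
\end{prop}
\begin{proof}
The map $H^0(\oO_\Gamma)\to H^0(\oO_{\Gamma_{\red}})$ is surjective, so $H^1(\fn)=0$.

\textit{Step 1.} Let $G$ be a nonzero acyclic sheaf with no proper nonzero acyclic subsheaf. We show that $\fn G=0$.

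Choose a finite morphism $\Gamma\to\PP^1$, with homogeneous coordinates $x,y$, and regard all sheaves as sheaves on $\PP^1$. Then $G=M\otimes\oO(-1)$ for a vector space $M$. By Castelnuovo-Mumford regularity, $\oO_\Gamma(1)$ and $\fn(1)$ are globally generated, and
\begin{align}\label{regularity}
H^0(\oO_\Gamma(2))=x\,H^0(\oO_\Gamma(1))+y\,H^0(\oO_\Gamma(1)).
\end{align}
A section of $\oO_\Gamma(1)$ acts on $G$ by a pencil $Ax+By$ with $A,B\in\End(M)$. The matrices $A$ which occur form a commutative unital subalgebra $\mathsf{A}$, the image of the fiber of $\oO_\Gamma$ at $y=0$. Likewise the matrices $B$ form a subalgebra $\mathsf{B}$. A subspace $M'\subseteq M$ preserved by both gives an acyclic subsheaf $M'\otimes\oO(-1)$. So $\mathsf{A}$ and $\mathsf{B}$ generate $\End(M)$ by Burnside's theorem.

Take two sections, acting by $Ax+By$ and $A'x+B'y$. Applying \eqref{regularity} to their product and taking the coefficient of $xy$, we get
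$$AB'+BA'\in\mathsf{A}+\mathsf{B}.$$
Hence $\mathsf{B}\mathsf{A}\subseteq\mathsf{A}\mathsf{B}$, where both sides denote linear spans of products. So $\mathsf{A}\mathsf{B}$ is a subalgebra, and
\begin{align}\label{AB}
\End(M)=\mathsf{A}\mathsf{B}.
\end{align}

Now suppose the first section lies in $\fn(1)$. The matrices $\Phi=At+B$ and $\Phi'=A't+B'$ over $\CC(t)$ commute, and $\Phi$ is nilpotent. Over an algebraic closure we may write $\Phi=gUg^{-1}$ and $\Phi'=gU'g^{-1}$, with $U$ strictly upper triangular and $U'$ upper triangular. Then $\tr(\Phi\Phi')=0$. Writing a dot for $d/dt$, we also have
$$\tr(\Phi\,\dot{\Phi}')=\tr(U\dot{U}')+\tr(g^{-1}\dot{g}\,[U',U])=0.$$
The first identity gives $\tr(AB')+\tr(BA')=0$ and the second gives $\tr(BA')=0$. So $\tr(AB')=0$ for all $B'\in\mathsf{B}$. The matrices $A$ coming from $\fn(1)$ form an ideal of $\mathsf{A}$. By \eqref{AB} they are orthogonal to $\End(M)$ for the trace form, so they vanish. By symmetry the matrices $B$ coming from $\fn(1)$ vanish too. Thus $\fn G=0$.

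\textit{Step 2.} We claim that every nonzero $G$ with $H^1(G)=0$ has a nonzero subsheaf which is killed by $\fn$ and has $H^1=0$. We use induction on the least $j$ with $\fn^jG=0$. If $H^0(G)=0$, apply Step 1 to a nonzero acyclic subsheaf of minimal rank over $\PP^1$. Otherwise take a nonzero section $s$. If $\fn s=0$, the subsheaf $\oO_\Gamma s$ has the required properties. If not, $\fn s$ is a nonzero quotient of $\fn$ killed by $\fn^{j-1}$, and the induction hypothesis applies to it.

Applying the claim to successive quotients of $G$ gives an increasing filtration, which terminates because $G$ is noetherian.
\end{proof}

\begin{cor}\label{cor dev}
In the situation of Proposition \ref{prop dev}, let $V$ be a vector bundle on $\Gamma$ whose restriction to $\Gamma_{\red}$ is globally generated. Then $H^1(G\otimes V)=0$. \qed
\end{cor}

\subsection{Lefschetz principle}
For a vector bundle $V$ on $X$, put $V^{[1]}:=\dR\pi_*f^*V$.

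\begin{prop}\label{prop Lef}
Let $i\colon X'\hookrightarrow X$ be the zero locus of a regular section of $V$, and assume that $X'$ is smooth. Suppose that $f^*V|_{\Gamma_{\red}}$ is globally generated for every membrane of class $\beta$. Then $V^{[1]}$ is a vector bundle on $R(X,\beta)$, and
$$\sum_{i_*\alpha=\beta}i_*[R(X',\alpha)]^{\vir}=e(V^{[1]})\cap[R(X,\beta)]^{\vir}.$$
\end{prop}
\begin{proof}
By Corollary \ref{cor dev}, $V^{[1]}$ is a vector bundle. The zero scheme of its induced section is $\coprod_{i_*\alpha=\beta} R(X',\alpha)$. On this scheme the normal bundle sequence gives a distinguished triangle
$$\dR\pi_*f^*T_{X'}\to\dR\pi_*f^*T_X\to V^{[1]}.$$
Since \eqref{obs} is functorial in $X$, the dual triangle maps compatibly to the triangle of cotangent complexes. The formula follows from the functoriality of virtual pull-backs \cite[Theorem 4.8]{Man}.
\end{proof}

\section{Proof of the Gopakumar-Vafa formula}\label{sect proof}

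In this section we prove Theorem \ref{intro thm 2}. Points are closed points, and Chow groups have rational coefficients. We use \cite{Ful} and \cite{Vis} for intersection theory on schemes and on Deligne-Mumford stacks.

\subsection{Set-up}
Let $\Ch:=\Ch(P,d)$. Its points are cycles with connected support and rational components. Chow forms \cite{KM} define morphisms
$$\cyc\colon\Mbar_{0,0}(P,d)\to\Ch,\qquad \cyc_k\colon R(P,d/k)\to\Ch\quad (k\mid d).$$
The second one lands in $\Ch$ because smooth rational curves are dense in $R(P,d/k)$.

Pairs of effective cycles $(w,z)$ with $z\in\Ch$ and $2w\leqslant z$ form a projective variety. Over the cycles supported on $X$, the number $c_1(X)\cdot w$ is locally constant. This shows that $\Ch^+(X,\beta)$ is open in $\Ch(X,\beta)$.

Remove from $\Ch$ the closed set of cycles which are supported on $X$ but do not belong to $\Ch^+(X,\beta)$. By Jouanolou's trick \cite{Jou}, what remains carries a torsor $B$ under a vector bundle, of some rank $a$, such that $B$ is an affine scheme. Let $B_X\subseteq B$ be the preimage of $\Ch^+(X,\beta)$. It is closed, and pull-back gives an isomorphism
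\begin{align}\label{homotopy}
A_*(\Ch^+(X,\beta))\cong A_{*+a}(B_X).
\end{align}
We also write $b$ for the cycle underlying a point $b\in B$, and $|b|$ for its support. Let $B_k\subseteq B$ be the locus of cycles $kC$ with $C$ a smooth rational curve. Put
$$Y_0:=\Mbar_{0,0}(P,d)\times_{\Ch}B,\qquad Y_k:=R(P,d/k)\times_{\Ch}B,\qquad Y:=Y_0\sqcup\coprod_{k\mid d}Y_k.$$
Then $Y$ is proper over $B$. Let $Y(X)\subseteq Y$ be the closed substack of maps to $X$, and let $\iI$ be its ideal. The universal curve $\pi\colon\cC\to Y$ has a proper morphism
$$\rho\colon\cC\to B\times P,$$
and $\bB:=\rho_*\oO_{\cC}$ is a coherent sheaf of algebras. For a point $y=(f\colon C_y\to P)$ of $Y$, we write $F_y:=f_*\oO_{C_y}$. Local sections of $\bB$ restrict to local sections of $F_y$.

Suppose $y$ lies over $B_X$ but not in $Y(X)$. Then $y$ is a membrane, and $I_XF_y$ is a nonzero ideal contained in the nilradical $\fn$ of $F_y$. Proposition \ref{prop dev} gives ideals $\fn=K_1\supset K_2\supset\cdots\supset 0$ with $H^1(K_i)=0$ and $\fn K_i\subseteq K_{i+1}$. Take the largest $i$ with $I_XF_y\subseteq K_i$, and set $K_y:=K_{i+1}$. Then
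\begin{align}\label{Ky}
K_y\subseteq\fn,\qquad H^1(K_y)=0,\qquad I_X^2F_y\subseteq K_y,\qquad I_XF_y\not\subseteq K_y.
\end{align}
We fix such an ideal for each such $y$. No continuity in $y$ is required.

\subsection{A common family of curves}
Consider the following conditions on a coherent subsheaf $\gG\subseteq\bB$.
\begin{enumerate}
\item[(a)] For every $k$, every $b\in B_k$ and every $x\in|b|$, each section of $\gG$ near $(b,x)$ takes the same value at all points of $\rho^{-1}(b,x)$.
\item[(b)] Local sections of $\gG$ vanish modulo $\iI^2\oO_{\cC}$.
\item[(c)] For every $y\notin Y(X)$ over $B_X$, local sections of $\gG$ restrict to sections of $K_y$.
\end{enumerate}
Each condition is preserved by sums of subsheaves. Let $\aA\subseteq\bB$ be the largest unipotently generated subsheaf satisfying (a). It is a subalgebra, by Lemma \ref{lem ug}(i). Let $\jJ\subseteq\aA$ be the largest coherent subsheaf satisfying (b) and (c). It is an ideal of $\aA$ containing $I_X^2\aA$.

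\begin{prop}\label{prop H1}
We have $H^1(\aA)=H^1(\jJ)=0$.
\end{prop}
\begin{proof}
Let $\gG$ be $\aA$ or $\jJ$, let $\xi\in H^1(\gG)$, and fix $b_0\in B$. It is enough to show that $\xi$ vanishes over a neighborhood of $b_0$. Choose a hyperplane $H$ and a finite affine cover $\{U_i\}$ of $P$ with $H\cap|b_0|\subset U_0$. On a principal open neighborhood $B_h$ of $b_0$ we still have $H\cap|b|\subset U_0$, and this intersection is then finite. Since the sheaves $F_y$ are pure, the algebras $H^0(F_y|_H)$ form a locally free algebra of positive rank on $Y|_{B_h}$.

Represent $\xi$ by a \v{C}ech cocycle $(\xi_{ij})$ for the cover $\{B\times U_i\}$. We have $\dR\pi_*\oO_{\cC}=\oO_Y$, and this remains true after any base change. So locally on $Y$ there are functions $u_i$ on $\rho^{-1}(B\times U_i)$ with
$$u_j-u_i=\xi_{ij},$$
unique up to adding one function on $Y$ to all of them. Over $B_h$ we remove this ambiguity by requiring
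\begin{align}\label{normalization}
\tr\big(u_0 \mid H^0(F_y|_H)\big)=0
\end{align}
as a function on $Y$. The local solutions then glue to sections $u_i$ of $\bB$ over $B_h\times U_i$, and their formation commutes with base change in $Y$. We check that, over $B_h$, they satisfy the same conditions as $\gG$.

For (a), let $b=kC$. The values of $\xi_{ij}$ define a function on $C\cap U_i\cap U_j$. It is regular, because $C$ is smooth and the function becomes regular on a finite cover. Write this cocycle on $C$ as $u^C_j-u^C_i$, with $\tr(u_0^C\mid\oO_{C\cap H})=0$. For $y$ over $b$, the functions $u_i-u_i^C$ glue to a constant on $(C_y)_{\red}$. The trace in \eqref{normalization} is the sum of the values of $u_0$, weighted by lengths. The length of $F_y|_H$ at $x$ is the multiplicity of $F_y$ along $C$ times the length of $\oO_{C\cap H}$ at $x$. So the constant is zero, which proves (a).

Now let $\gG=\jJ$. The cocycle vanishes modulo $\iI^2\oO_{\cC}$, so the $u_i$ do too, by uniqueness. This is (b). For (c), we use $H^1(K_y)=0$ to write the restricted cocycle as the coboundary of a cochain in $K_y$. This cochain is nilpotent, so it satisfies \eqref{normalization}. It is therefore the restriction of $(u_i)$.

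The $u_i$ define a section $\bar{u}$ of $\bB/\gG$ over $B_h\times P$, whose boundary is the restriction of $\xi$. Extend $h^n\bar{u}$ to $B\times P$ for some $n$, and multiply the extension by a further large power of $h$. Let $\gG'\subseteq\bB$ be the preimage of the subsheaf generated by the resulting section. Then $\gG'$ satisfies the same conditions as $\gG$. Indeed, (a) and (c) were checked where $h\neq 0$, and the extra factor of $h$ takes care of the points where $h=0$. For (b), we use that a section of $\rho_*(\oO_{\cC}/\iI^2\oO_{\cC})$ which vanishes over $B_h$ is killed by a power of $h$.

The sheaf $\aA+\gG'$ is unipotently generated and satisfies (a), so $\gG'\subseteq\aA$. By maximality, $\gG'=\gG$. Thus $\bar{u}=0$, and $\xi$ vanishes over $B_h$.
\end{proof}

Let $Z:=\Spec\aA$, which is finite over $B\times P$. The morphism $\rho$ factors through a surjection $\cC\to Z$. So the fibers $Z_b$ have dimension one, and $H^1(\oO_Z)=0$. For $b=kC\in B_k$, condition (a) says that $Z_b\to C$ is bijective. Since $C$ is smooth, this gives
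\begin{align}\label{reduced fiber}
(Z_b)_{\red}\cong C.
\end{align}

\subsection{Equations for $X$}
Let $\Sigma\subseteq B\times P$ be the scheme theoretic image of $Z$. By \textit{shrinking} $B$ we mean replacing it by an affine \'etale $B$-scheme which is an isomorphism over $B_X$, and pulling back all of the above objects. This preserves Proposition \ref{prop H1} and \eqref{reduced fiber}. The sheaf $\aA$ remains unipotently generated, and $B\to\Ch$ remains smooth of relative dimension $a$.

\begin{lem}\label{lem bundle}
After shrinking $B$, there is a vector bundle $\tE$ on $\Sigma$ which restricts to $E=N_{X/P}$ on $\Sigma\cap(B\times X)$ and has the following properties.

\emph{(i)} The pull-back of $\tE$ to $Z$ is globally generated.

\emph{(ii)} For a cycle $w$ supported on $|b|$, put $c(w):=(N+1)\deg w-c_1(\tE)\cdot w$. Then $c(b)=c_1(X)\cdot\beta$, and $c(C)\geqslant 0$ for every curve $C$ with $2C\leqslant b$.
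\end{lem}
\begin{proof}
Let $\mathfrak{a}$ be the ideal of $B_X$. We first work over the spectrum of the $\mathfrak{a}$-adic completion of $\oO(B)$. As $H^2$ of every coherent sheaf on $\Sigma$ vanishes, $E$ extends successively to the subschemes of $\Sigma$ defined by the powers of $I_X$. Some power of $I_X\oO_\Sigma$ is contained in $\mathfrak{a}\oO_\Sigma$. So Grothendieck's existence theorem gives $\tE$ over the completion, together with the identification of its restriction with $E$. These data are of finite presentation. By Artin-Popescu approximation for henselian pairs \cite[Smoothing Ring Maps]{Stacks}, such data exist over the henselization along $\mathfrak{a}$, hence after shrinking $B$.

For (i), let $p\in Z$ lie over $b\in B_X$. Its ideal satisfies $H^1(\fm_p)=0$ by Proposition \ref{prop H1}. The curve $(Z_b)_{\red}$ maps to $X$, so $\tE$ is globally generated on it. Corollary \ref{cor dev} gives
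$$H^1(\fm_p\otimes\tE)\otimes_{\oO(B)}\CC(b)=H^1\big((\fm_p\otimes\oO_{Z_b})\otimes\tE\big)=0.$$
By Nakayama's lemma $H^1(\fm_p\otimes\tE)$ vanishes near $b$, so $\tE$ is generated at $p$ by its sections on $Z$. The locus where it is not generated has closed image in $B$, disjoint from $B_X$, and we remove it by shrinking.

For (ii), the function $c$ is locally constant in families of cycles, and $c(w)=c_1(X)\cdot w$ over $B_X$. The pairs $(w,b)$ with $w$ effective and $2w\leqslant b$ form a space proper over $B$. So the locus where (ii) fails is closed and disjoint from $B_X$.
\end{proof}

Let $\Theta\subseteq Z_b$ be a closed subscheme with $H^0(\oO_\Theta)=\CC$. Its ideal in $Z$ has $H^1=0$. By Lemma \ref{lem bundle}(i), restriction is therefore surjective:
\begin{align}\label{surj}
H^0(Z,\tE)\twoheadrightarrow H^0(\Theta,\tE).
\end{align}
Lemma \ref{lem bundle}(i) also shows that $\widetilde{\eE}:=\pi_*\rho^*\tE$ is a vector bundle on $Y$. It restricts to $\eE$ on $Y(X)$. Every section of $\tE$ on $Z$ induces a section of $\widetilde{\eE}$ on all components of $Y$ at once.

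\begin{lem}\label{lem section}
After shrinking $B$, there is $s\in H^0(Z,\tE)$ such that the induced section of $\widetilde{\eE}$ has zero scheme $Y(X)$, and induces the map $\kappa\colon\eE^\vee\to\iI/\iI^2$ of \eqref{kappa}.
\end{lem}
\begin{proof}
The identity of $E$ is a section of $(I_X/I_X^2)\otimes E$. It gives a section of $(I_X\aA/I_X^2\aA)\otimes\tE$, hence of $(\aA/\jJ)\otimes\tE$. Since $H^1(\jJ\otimes\tE)=0$, this lifts to a section $s$ on $Z$.

By (b), the induced section of $\widetilde{\eE}$ vanishes on $Y(X)$ and is equal to $\kappa$ modulo $\iI^2$. As $\kappa$ is surjective, its zero scheme coincides with $Y(X)$ in a neighborhood of $Y(X)$. Let $y\notin Y(X)$ lie over $B_X$. By (c), the components of $s$ in a local frame generate the image of $I_XF_y$ in $F_y/K_y$, which is nonzero by \eqref{Ky}. So $y$ is not a zero. The zeros outside $Y(X)$ thus have closed image in $B$, disjoint from $B_X$, and we remove it by shrinking.
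\end{proof}

\subsection{Dimension count}
Choose a finite dimensional subspace $\Lambda\subseteq H^0(Z,\tE)$ which generates this module over $\oO(B)$. By \eqref{surj}, $\Lambda$ surjects onto $H^0(\Theta,\tE)$ for every $\Theta$ as there. The sections
$$s_\lambda:=s+\lambda,\qquad \lambda\in\Lambda,$$
induce a section of $\widetilde{\eE}$ on $Y\times\Lambda$. Let $W_i\subseteq Y_i\times\Lambda$ be its zero locus, and let $\zeta_i\in A_*(W_i)$ be its localized Euler class.

Let $\mathsf{K}$ be the set of all divisors of $d$ if $c_1(X)\cdot\beta=0$, and let $\mathsf{K}=\{1\}$ otherwise. By \eqref{dim P} and Riemann-Roch, the classes $\zeta_0$ and $\zeta_k$ for $k\in\mathsf{K}$ have dimension
$$\delta:=\vd+a+\dim\Lambda.$$
Let $T\subseteq B\times\Lambda$ be the union of the images of all $W_i$, and let $p\colon W_i\to T$ be the projections, which are proper.

For $k\in\mathsf{K}$, let $W_k^\circ\subseteq W_k$ be the open subscheme where the membrane is a smooth embedded curve $C$. It is defined by the equation $s_\lambda|_C=0$, which is transverse by \eqref{surj}. So it is smooth of pure dimension $\delta$. By \eqref{reduced fiber}, it maps bijectively onto
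$$T_k:=T\cap(B_k\times\Lambda).$$

\begin{lem}\label{lem dim}
The complement of $\bigcup_{k\in\mathsf{K}}T_k$ in $T$ has dimension less than $\delta$.
\end{lem}
\begin{proof}
Consider the points $b=\sum_{i=1}^rk_iC_i$, where the $C_i$ are distinct integral curves of fixed degrees $d_i$, and the numbers $k_i$ and $c(C_i)$ are fixed. There are finitely many such types. Rational curves of degree $d_i$ in $P$ form an irreducible family of dimension $(N+1)d_i+N-3$. By homogeneity, those meeting a given curve have codimension at least $N-2$. Since $|b|$ is connected, the points $b$ of the given type form a set of dimension at most
\begin{align}\label{base dim}
a+(N+1)\sum_id_i+N-3-(r-1).
\end{align}
If $r=1$, those with $C_1$ singular form a set of smaller dimension.

If $(b,\lambda)\in T$, then $s_\lambda$ vanishes on the reduced image $\Theta\subseteq Z_b$ of some curve $C_y$. This is a connected union of components of $Z_b$ which maps onto $|b|$. For given $b$ there are finitely many such $\Theta$, and each has $\chi(\oO_\Theta)=1$. By \eqref{surj} and Lemma \ref{lem bundle}(i), vanishing on $\Theta$ imposes
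$$h^0(\Theta,\tE)=N-m+c_1(\tE)\cdot\Theta\geqslant N-m+\sum_ic_1(\tE)\cdot C_i$$
independent conditions on $\lambda$. Combining this with \eqref{base dim}, the corresponding part of $T$ has dimension at most
$$a+\dim\Lambda+m-3+\sum_ic(C_i)-(r-1)=\delta-(r-1)-\sum_i(k_i-1)\,c(C_i).$$
By Lemma \ref{lem bundle}(ii), every term $(k_i-1)c(C_i)$ is non-negative. So dimension $\delta$ can be reached only if $r=1$, the curve $C_1$ is smooth, and $(k_1-1)c(C_1)=0$. The last condition says that $k_1\in\mathsf{K}$.
\end{proof}

\subsection{Multiples of a smooth curve}
Fix $k\in\mathsf{K}$ with $k\geqslant 2$, and a point $b=kC\in B_k$. Put $e:=\deg C$. Then $c(C)=0$. Writing $\oO_C(-1)$ for the line bundle of degree $-1$ on $C\cong\PP^1$, we have
\begin{align}\label{two h0}
h^0(\tE|_C\otimes\oO_C(-1))=(N+1)e,\qquad h^0(N_{C/P}\otimes\oO_C(-1))=(N+1)e-2.
\end{align}
By \eqref{reduced fiber} we may regard $C$ as a closed subscheme of $Z$. Let $\mathfrak{i}\subset\aA$ be its ideal, and let
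$$\fc:=\mathfrak{i}/(\mathfrak{i}^2+\fm_b\aA)$$
be its conormal sheaf in $Z_b$. The fiber of $T_k$ over $b$ is the affine space of those $\lambda$ with $s_\lambda\in H^0(\mathfrak{i}\otimes\tE)$. For such $\lambda$, we have a linear map
$$D_\lambda\colon\Hom(\fc,\oO_C(-1))\to H^0(\tE|_C\otimes\oO_C(-1)),\qquad v\mapsto v(s_\lambda).$$

\begin{lem}\label{lem inj}
For general $\lambda$ in the fiber of $T_k$ over $b$, the map $D_\lambda$ is injective.
\end{lem}
\begin{proof}
Since $\oO_P\to\aA/\mathfrak{i}$ is surjective, the cokernel of $N_{C/P}^\vee\to\fc$ is
$$\aA/(\oO_P\cdot 1+\mathfrak{i}^2+\fm_b\aA).$$
This sheaf is unipotently generated, so it has no nonzero map to $\oO_C(-1)$. By \eqref{two h0}, we get
$$\dim\Hom(\fc,\oO_C(-1))\leqslant (N+1)e-2.$$
Let $v\colon\fc\to\oO_C(-1)$ be nonzero. Its image is a quotient of $\mathfrak{i}$, so it has $H^1=0$, and hence $v$ is surjective. The kernel of $\mathfrak{i}\to\oO_C(-1)$ defines a subscheme $\Theta\subseteq Z_b$ with $H^0(\oO_\Theta)=\CC$. By \eqref{surj} and \eqref{two h0}, the equation $v(s_\lambda)=0$ imposes $(N+1)e$ independent conditions on the fiber. This exceeds the dimension of the space of all $v$.
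\end{proof}

\begin{prop}\label{prop mult}
In $A_\delta(T)$ we have
$$p_*\zeta_j=[\overline{T}_j]\quad (j\in\mathsf{K}),\qquad p_*\zeta_0=\sum_{k\in\mathsf{K}}\frac{1}{k^3}\,[\overline{T}_k].$$
\end{prop}
\begin{proof}
By Lemma \ref{lem dim}, the irreducible components of the closures $\overline{T}_k$, $k\in\mathsf{K}$, form a basis of $A_\delta(T)$. We compute the coefficients at a general point $(b,\lambda)$ of such a component, where $b=kC$. If $k\geqslant 2$, we may assume that $D_\lambda$ is injective, by Lemma \ref{lem inj}.

\textit{Membranes.} The fiber of $Y_j$ over $b$ is empty unless $j$ divides $k$. For $j=k$ it consists of the embedded curve $C$ alone. Transversality along $W_k^\circ$ then shows that the coefficient in $p_*\zeta_k$ is $1$.

Suppose that $j<k$, and that $y=(\Gamma\to P)$ gives a point of $W_j$ over $(b,\lambda)$. The image of $\aA\to F_y$ contains $1$ and has $H^1=0$, so it has positive Euler characteristic. By stability it is all of $F_y$. Thus $\Gamma$ is a closed subscheme of $Z_b$. It has multiplicity $k/j\geqslant 2$ along $C$, so its nilradical $\fn$ is nonzero and acyclic. The graded pieces of the filtration of $\fn$ from Proposition \ref{prop dev} have non-negative Euler characteristics with sum zero. So they are acyclic sheaves on $C$, that is, sums of copies of $\oO_C(-1)$. We obtain a surjection $\mathfrak{i}\to\fn\to\oO_C(-1)$, hence a nonzero $v\colon\fc\to\oO_C(-1)$. Since $s_\lambda|_\Gamma=0$ we have $D_\lambda(v)=0$, a contradiction. So the coefficient in $p_*\zeta_j$ is zero for $j\neq k$.

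\textit{Stable maps.} If $k=1$, then $Y_0$ and $Y_1$ agree near the embedded curve $C$, and the coefficient in $p_*\zeta_0$ is $1$. Let $k\geqslant 2$. Let $S\to W_k^\circ$ be the relative moduli stack of genus zero degree $k$ stable maps to the universal smooth curve. It is smooth, with fibers $\Mbar_{0,0}(\PP^1,k)$. By \eqref{reduced fiber} there is a morphism $S\to W_0$, and it is bijective over a neighborhood of $(b,\lambda)$. We claim that it is an isomorphism near the fiber over $(b,\lambda)$. It preserves automorphism groups and is injective on tangent spaces, so it is enough to show that it is surjective on tangent spaces along this fiber.

Let $\varphi\colon C_y\to C$ be a stable map of degree $k$. The sheaf $Q:=\varphi_*\oO_{C_y}/\oO_C$ is acyclic, so $Q\cong\oO_C(-1)^{\oplus(k-1)}$. There is an exact sequence
\begin{align}\label{tangent}
0\to T_\varphi\Mbar_{0,0}(C,k)\to T_\varphi\Mbar_{0,0}(P,d)\to H^0(\varphi^*N_{C/P})\to 0.
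\end{align}
A tangent vector to $\Mbar_{0,0}(P,d)$ is a deformation through covers of smooth curves if and only if its image in the last term comes from $H^0(N_{C/P})$. Equivalently, its image in $H^0(N_{C/P}\otimes Q)$ vanishes.

A tangent vector to $W_0$ at $(\varphi,b,\lambda)$ gives a first order deformation of $C_y\to Z$, hence a homomorphism $\mathfrak{i}/\mathfrak{i}^2\to\varphi_*\oO_{C_y}$. This sends $\fm_b$ to constants, so it induces $v\colon\fc\to Q$. Differentiate the equation of $W_0$ and project to $H^0(\tE\otimes Q)$. The variation of $\lambda$ is pulled back from $C$ and projects to zero, so we obtain $v(s_\lambda)=0$. As $D_\lambda$ is injective, $v=0$. The image of our tangent vector in $H^0(N_{C/P}\otimes Q)$ is the composition of $N_{C/P}^\vee\to\fc$ with $v$, so it vanishes. Thus the vector is a deformation through covers of smooth curves. On the smooth stack of such covers, the equation of $W_0$ is the pull-back of the equation of $W_k^\circ$. This proves the claim.

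Near the fiber, $\zeta_0$ is therefore the Euler class of the excess bundle $\widetilde{\eE}/N_{S/Y_0\times\Lambda}$, which has rank $2k-2$. We compute in $K$-theory on the fiber $\Mbar_{0,0}(C,k)$, modulo trivial bundles. By \eqref{tangent}, the class of the excess bundle is
$$\pi_*\varphi^*\tE-\pi_*\varphi^*N_{C/P}.$$
The sheaves $Q$ form a family $\qQ\boxtimes\oO_C(-1)$, where $\qQ\cong R^1\pi_*\varphi^*\oO_C(-1)$. So for a globally generated bundle $V$ on $C$, the class of $\pi_*\varphi^*V$ is $h^0(V\otimes\oO_C(-1))\cdot\qQ$. By \eqref{two h0}, the excess bundle has class $2\qQ$. The coefficient in $p_*\zeta_0$ is then $k^{-3}$ by \eqref{AM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro thm 2}]
By Proposition \ref{prop mult}, we have
$$p_*\zeta_0=\sum_{k\in\mathsf{K}}\frac{1}{k^3}\,p_*\zeta_k\quad\text{in }A_\delta(T).$$
Apply the Gysin map of $\{0\}\hookrightarrow\Lambda$. It commutes with proper push-forward and with localized Euler classes. By Lemma \ref{lem section}, the fiber of $T$ over $0$ lies in $B_X$. By the same lemma and \eqref{vir}, the class $0^!\zeta_0$ is the flat pull-back of $[\Mbar_{0,0}(X,\beta)]^{\vir}$, and $0^!\zeta_k$ is the flat pull-back of $\sum_{k\alpha=\beta}[R(X,\alpha)]^{\vir}$. So the required identity holds after pull-back to $B_X$, and we conclude by \eqref{homotopy}.
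\end{proof}

\section{Applications}

\subsection{Calabi-Yau manifolds}

\begin{cor}\label{cor GV}
Suppose that $c_1(X)\cdot\beta=0$, and that $c_1(X)\cdot C=0$ for every component $C$ of a cycle in $\Ch(X,\beta)$. Then
$$n_{0,\beta}(\gamma_1,\ldots,\gamma_l)=\int_{[M_1(X,\beta)]^{\vir}_0}\tau(\gamma_1)\cdots\tau(\gamma_l).$$
In particular, this holds for every $\beta$ if $X$ is Calabi-Yau.
\end{cor}
\begin{proof}
Here $\Ch^+(X,\beta)=\Ch(X,\beta)$ is projective. Integrating $\gamma$ over the universal cycle gives a cohomology class $\bar{\tau}(\gamma)$ on it. The invariant $\mathrm{GW}_{0,\beta}(\gamma_1,\ldots,\gamma_l)$ is the integral of $\prod_i\bar{\tau}(\gamma_i)$ over $\cyc_*[\Mbar_{0,0}(X,\beta)]^{\vir}$, and $\cyc_k^*\bar{\tau}(\gamma)=k\,\tau(\gamma)$. So Theorem \ref{intro thm 2} gives
$$\mathrm{GW}_{0,\beta}(\gamma_1,\ldots,\gamma_l)=\sum_{k\alpha=\beta}k^{l-3}\int_{[M_1(X,\alpha)]^{\vir}_0}\tau(\gamma_1)\cdots\tau(\gamma_l).$$
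The hypothesis passes from $\beta$ to each $\alpha$ in the sum. Comparing with \eqref{def GV}, the result follows by induction on the degree.
\end{proof}

\subsection{Tautological invariants of 4-folds}

\begin{cor}\label{cor taut}
Let $i\colon D\hookrightarrow X$ be a smooth divisor in a smooth projective 4-fold and $L=\oO_X(D)$. Suppose that $L\cdot C=c_1(X)\cdot C\geqslant 0$ for every component $C$ of a cycle in $\Ch(X,\beta)$. Then $L^{[1]}$ is a vector bundle on $R(X,\beta)$, and
$$\int_{[R(X,\beta)]^{\vir}}e(L^{[1]})=\sum_{i_*\alpha=\beta}n_{0,\alpha}(D),$$
where the sum runs over the classes $\alpha$ of genus zero stable maps to $D$.
\end{cor}
\begin{proof}
On a reduced genus zero curve, a line bundle is determined by its degrees on the components. If these are non-negative, it is represented by a sum of smooth points which can be moved freely, so it is globally generated. Hence Proposition \ref{prop Lef} applies to $L$, and the left hand side is the sum of the degrees of the classes $[R(D,\alpha)]^{\vir}$ with $i_*\alpha=\beta$. By adjunction, $c_1(D)\cdot C=0$ for every component $C$ of a cycle in $\Ch(D,\alpha)$. So Corollary \ref{cor GV}, applied to $D$ with $l=0$, identifies these degrees with $n_{0,\alpha}(D)$.
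\end{proof}

\end{document}
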